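\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\dbar{\overline\partial}
\def\Ob{\overline\Omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{lem}{LEMMA}[section]
\newtheorem{theo}[lem]{THEOREM}
\newtheorem{coro}[lem]{COROLLARY}
\newtheorem{prop}[lem]{PROPOSITION}

\begin{document}
\title[Bergman kernel on real-analytic Hartogs domains]
{The Bergman kernel on Hartogs domains with real-analytic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pseudoconvex complete Hartogs domains with real-analytic boundary in $\CC^2$ on which the Bergman kernel continues across the boundary and the $\dbar$-Neumann problem is globally analytic hypoelliptic. Both properties fail on a convex quartic domain in every dimension $n\ge2$.
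\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with real-analytic boundary. Let $K_\Omega$ be its Bergman kernel, $P$ its Bergman projection, and $N$ its $\dbar$-Neumann operator on $(0,1)$-forms. Both $P$ and $N$ preserve smoothness up to the boundary [Kn], [DF2]. The problem of global analytic regularity asks whether they preserve $C^\omega(\Ob)$. A formally weaker property is Bell's condition Q [Be], which requires $P\chi$ to extend holomorphically past $\Ob$ for every $\chi\in C_0^\infty(\Omega)$. (The functions $K_\Omega(\cdot,\zeta)$ have this form, with $\chi$ radial about $\zeta$.)

We show that these properties can fail, and we decide exactly when they hold for complete Hartogs domains in $\CC^2$.

\begin{theo}\label{T:maingen}
Let $\Omega=\{(z,w)\in\CC\times D;\ |z|^2<\rho(w)\}$ be a bounded pseudoconvex domain with real-analytic boundary. The following are equivalent.
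\begin{enumerate}
\item[i)] For every $\zeta\in\Omega$, the function $K_\Omega(\cdot,\zeta)$ extends holomorphically to a neighborhood of $\Ob$.
\item[ii)] $P$ maps $C^\omega(\Ob)$ into itself.
\item[iii)] $N$ maps $C^\omega_{(0,1)}(\Ob)$ into itself.
\item[iv)] The type of $\partial\Omega$ is constant along each component of $\partial\Omega\cap\{z=0\}$.
\end{enumerate}
\end{theo}

\begin{theo}\label{T:example}
For $n\ge2$ the domain
\begin{equation}\label{E:example}
\left\{(z,w)\in\CC^{n-1}\times\CC;\ |w|^2+\tfrac12|w-1|^2|z|^2+|z|^4<1\right\}
\end{equation}
is convex, and is strictly pseudoconvex except at $(0,1)$. If the last coordinate of $\zeta$ lies outside a certain discrete subset of the unit disc, then $K_\Omega(\cdot,\zeta)$ belongs to no Gevrey class $G^s(\Ob)$ with $s<4/3$. Condition Q fails, and neither $P$ nor $N$ preserves analyticity on $\Ob$.
\end{theo}

Here $f\in G^s(\Ob)$ means that $|\partial^\alpha f|\le C^{|\alpha|+1}(|\alpha|!)^s$ on $\Omega$, so that $G^1=C^\omega$. The negative assertions come from Theorem \ref{T:main} below. That theorem also covers the Szeg\H o kernel, and it gives the exact Gevrey order when $\zeta$ lies on the axis $z=0$.

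Global analytic regularity is known for strictly pseudoconvex domains [DT], [Km], and under symmetry hypotheses, as for the circular domains of [Che]. In the smooth category, $P$ is regular on every smoothly bounded complete Hartogs domain in $\CC^2$ [BS]. The closest negative results concern operators on the boundary. Christ [Ch1] found a domain whose Szeg\H o projection does not preserve analyticity, and Tolli [To] showed that global analytic regularity for $\dbar_b$ can fail on a convex domain with one flat point. To our knowledge the questions for $P$, for $N$ and for condition Q had remained open. We do not attempt a characterization for domains without symmetry.

Our method is adapted from the work of Barrett and Vassiliadou [BV] on the intersection of two balls. They use a rotation and a dilation to write the kernel in terms of Fourier integrals of reciprocals of Laplace transforms. They then move the contour to a zero-free line, and the zeroes that have been crossed determine the singularities. In our setting the dilation exists only in a high-frequency limit. The shifted integral is therefore an approximate inverse, and we use it to prove an a priori estimate. The idea that zeroes of an entire function obstruct analyticity is found in [CG], [Ch1] and [Ch2]. Playing an assumed estimate against a pole of a scaled model goes back to [Ba]. The positive part of Theorem \ref{T:maingen} uses the vector field method of [DT] and [Km].

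In \S\ref{S:geom} we describe the boundary near the axis. In \S\ref{S:Bker} we reduce to a matrix built from a Laplace transform and state the precise result. The shifted integrals are estimated in \S\ref{S:est}, and the theorems are proved in \S\ref{S:reg}.

\section{Geometry of the boundary near the axis}\label{S:geom}

Unless more is specified, we let $d\ge1$ and consider a bounded domain
$$
\Omega=\{(z,w)\in\CC^d\times D;\ |z|^2<\rho(w)\},\qquad \rho>0\text{ on }D,
$$
with real-analytic boundary. We put $u=|z|^2$. The boundary contains no complex curve [DF2], so $\rho(w)\to0$ as $w\to\partial D$. At a boundary point with $z=0$ the normal points in the $w$ direction, by symmetry. Hence $\partial D$ consists of finitely many disjoint analytic Jordan curves.

Fix one such curve $\Gamma$. Map the side of $\Gamma$ in the Riemann sphere that contains $D$ conformally onto the unit disc. This map is conformal near $\overline D$, and we use it as the coordinate $w$. Thus $D$ lies in the unit disc and $\Gamma$ is the unit circle. Write $w=e^{i(t+iy)}$. For a small $y_0>0$, the part of $\Omega$ where $y\le y_0$ is given by
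\begin{equation}\label{E:phi}
y>\phi(u,t)=\sum_{k\ge1}a_k(t)u^k .
\end{equation}
Here $\phi$ is analytic, $2\pi$-periodic in $t$, and strictly increasing for small $u\ge0$.

Let $m(t)$ be the least $k$ with $a_k(t)\ne0$. The type of the boundary at $(0,e^{it})$ is $2m(t)$. The function $m$ equals its minimum $m_*$ except at finitely many points of $\Gamma$, which we call \emph{jump points}. Condition iv) of Theorem \ref{T:maingen} says that no component of $\partial D$ has a jump point.

Let $m^*=\max m$. We work with $0\le u\le u_0$, where $u_0$ will be decreased finitely many times.

\begin{lem}\label{L:size}
Uniformly in real $t$ and $0\le u\le u_0$,
$$
\phi(u,t)\asymp\phi^\sharp(u,t):=\sum_{k\le m^*}|a_k(t)|u^k\ge cu^{m^*}.
$$
\end{lem}

\begin{proof}
The last inequality follows from compactness. By equivalence of norms on polynomials of degree at most $m^*$, the maximum of $|\sum_{k\le m^*}a_k(t)v^k|$ over $0\le v\le u$ is comparable to $\phi^\sharp(u,t)$. Since $\phi$ is increasing, this maximum is $\phi(u,t)+O(u^{m^*+1})$. The error is absorbed when $u_0$ is small.
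\end{proof}

Let $t_0$ be a jump point and $m=m(t_0)$. Let $n_k$ be the order of vanishing of $a_k$ at $t_0$. For $k<m$ we have $n_k\ge1$, and at least one of these orders is finite. Set
\begin{equation}\label{E:sigma}
\sigma(t_0)=\max_{1\le k<m}\frac{1-k/m}{n_k}\in(0,1),\qquad \sigma=\max\sigma(t_0).
\end{equation}
The second maximum is over the jump points on all components of $\partial D$.

Since $k/m+\sigma n_k\ge1$ for $k\le m$, there is $\epsilon>0$ such that
\begin{equation}\label{E:scale}
2\tau\phi(\tau^{-1/m}v,\,t_0+\tau^{-\sigma}\xi)=p(v,\xi)+O\left(\tau^{-\epsilon}(1+v)^{m+1}\right)
\end{equation}
as $\tau\to\infty$, for bounded complex $\xi$ and $0\le v\le u_0\tau^{1/m}$. Here
$$
p(v,\xi)=\sum_{k/m+\sigma n_k=1}p_k\,\xi^{n_k}v^k,\qquad p_k\in\RR\setminus\{0\},\quad p_m>0 .
$$
The polynomial $p$ depends on $\xi$ exactly when $\sigma(t_0)=\sigma$. For real $\xi$ it is nondecreasing in $v\ge0$, being a limit of such functions.

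In the absence of jump points there is a substitute for a transverse symmetry. Let $H$ denote the complex tangent bundle of $\partial\Omega$.

\begin{prop}\label{P:field}
Let $d=1$, and let $\Omega$ be pseudoconvex with no jump points. Then there is a real-analytic vector field $T$ on $\partial\Omega$ that is everywhere transverse to $H$ and satisfies $[T,H]\subset H$.
\end{prop}

\begin{proof}
Let $r$ be the solution of $\Delta r=1$ in $\Omega$ with $r=0$ on $\partial\Omega$. It is a rotation-invariant defining function, analytic near $\Ob$ by [MN]. The real form $\theta=-i\partial r|_{\partial\Omega}$ has kernel $H$. Let $X,Y$ be the real and imaginary parts of $r_w\partial_z-r_z\partial_w$, and let $\mu=d\theta(X,Y)$. The function $\mu$ vanishes on no open set.

Call an analytic field $Z$ \emph{admissible} if $\mu$ divides $(\mathcal L_Z\theta)(X)$ and $(\mathcal L_Z\theta)(Y)$. Adding $aX+bY$ to $Z$ changes these functions by $-b\mu$ and $a\mu$. So it suffices to find a global admissible field with $\theta(Z)>0$. Note that every field divisible by $\mu^2$ is admissible.

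The generator $R$ of the rotations in $z$ is admissible, and $\theta(R)=zr_z\ge0$. We claim that $zr_z\neq0$ at boundary points with $z\ne0$. Near such a point there is a defining function $r'$ for which $-(-r')^{2/3}$ is plurisubharmonic in $\Omega$, since locally every exponent less than $1$ is available [DF1]. Hopf's lemma on the disc $\{(xz,w);\ |x|<1\}\subset\Ob$, whose points near $x=1$ lie in $\Omega$, gives $-r'(xz,w)\ge c(1-x)^{3/2}$ as $x\uparrow1$. This excludes vanishing to second order and proves the claim.

Near $\Gamma$ use the coordinates $(z,t)$ on $\partial\Omega$, with $z=x_1+ix_2$. By \eqref{E:phi}, $\theta$ is a nonvanishing multiple of
$$
\theta'=dt+\alpha\,du+\beta\,(x_1dx_2-x_2dx_1),\qquad
\alpha=\frac{\phi_t\phi_u}{1+\phi_t^2},\quad\beta=\frac{2\phi_u}{1+\phi_t^2}.
$$
As $m$ is constant, $\phi$ is a unit times $u^m$. Hence $\beta$ is a unit times $u^{m-1}$, and $u^{2m-1}$ divides $\alpha$. From
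$$
\theta'\wedge d\theta'=2\left((u\beta)_u+u(\beta\alpha_t-\alpha\beta_t)\right)dt\wedge dx_1\wedge dx_2
$$
we see that $\mu$ is a unit times $u^{m-1}$. This divides $\alpha_t$ and $\beta_t$, so $\partial_t$ is admissible near $\Gamma$. We also see that $\Gamma$ is isolated in the zero set of $u\mu^2$.

By Cartan's Theorem B [Ca], there is an analytic field $Z_1$ on $\partial\Omega$ that is congruent modulo $u\mu^2$ to $\pm\partial_t$ near each $\Gamma$, and to $0$ near the other zeroes of $\mu$. It is admissible. Choose the signs so that $\theta(Z_1)>0$ on the axis. Then $Z=Z_1+CR$ works for large $C$.
\end{proof}

\section{The Bergman kernel on the axis}\label{S:Bker}

Let $K$ be the Bergman kernel of $\Omega$, or its Szeg\H o kernel with respect to a positive analytic boundary density that is invariant under unitary maps of $z$. The change of coordinates in \S\ref{S:geom} preserves this setting and does not affect Gevrey regularity.

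Let $\mathcal H$ be the subspace of the corresponding Bergman or Hardy space consisting of the functions invariant under unitary maps of $z$. These are holomorphic functions of $w\in D$ alone. If $K_\omega\in\mathcal H$ represents evaluation at $\omega\in D$, then by symmetry
\begin{equation}\label{E:axis}
K((z,w),(0,\omega))=K((0,w),(\zeta',\omega))=K_\omega(w).
\end{equation}

For $f\in\mathcal H$ define the Laurent coefficients and the moments by
$$
f(w)=\sum_{j\in\ZZ}c_j(f)w^{j-1}\quad(0<y\le y_0),\qquad
b_k(f)=\frac1{2\pi}\langle f,w^{k-1}\rangle\quad(k\ge1).
$$
The mean value property gives $|f(w)|\le Cy^{-d-1}\|f\|$. Consequently
\begin{equation}\label{E:poly}
|c_j(f)|\le Cj^{d+1}\|f\|\qquad(j\ge1).
\end{equation}

The two sequences are linked by the Laplace transform
\begin{equation}\label{E:F}
F(t,\tau)=\tau^{-\kappa}\int_0^{u_0}u^{d-1}a(u,t)\,e^{-2\tau\phi(u,t)}\,du .
\end{equation}
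In the Bergman case $\kappa=1$ and $a=\pi^d/(2(d-1)!)$. In the Szeg\H o case $\kappa=0$, and $a$ is the positive analytic function for which the boundary measure pushes forward to $u^{d-1}a\,e^{-2\phi}\,du\,dt$. Let $\widehat F(l,\tau)$ be the $l$th Fourier coefficient of $F(\cdot,\tau)$. We introduce the Hermitian matrix
$$
G_{kj}=\widehat F\left(k-j,\tfrac{j+k}2\right)\qquad(j,k\ge1).
$$

\begin{lem}\label{L:moments}
There is $c>0$ such that, for $f\in\mathcal H$ and $k\ge1$,
$$
b_k(f)=\sum_{j\ge1}G_{kj}\,c_j(f)+O\left(e^{-ck}\|f\|\right).
$$
\end{lem}

\begin{proof}
Choose $\eta>0$ so that $\phi$ and $a$ are holomorphic for $|\Im t|\le\eta$. Since $\phi(0,t)=0$, we may assume that $|\phi|\le y_0$ and $|\phi_t|\le\frac12$ there. Then $\Re\phi(u,t\pm i\eta)\ge-\eta/2$ for real $t$.

Outside the set $\{u\le u_0,\ y\le y_0\}$ we have $|w|\le e^{-c}$ on $\Ob$. That part of the integral defining $b_k(f)$ goes into the error. In the remaining part write $f=f_++f_-$, where $f_+=\sum_{j\ge1}c_jw^{j-1}$.

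The function $f_-$ is holomorphic and $O(\|f\|)$ for $|w|\ge e^{-y_0}$. In its integral, replace $t$ by $t-i\eta$. The variable $y$ then runs along the segment from $\phi(u,t-i\eta)$ to $y_0$, or equals $\phi(u,t-i\eta)$ in the Szeg\H o case. The factor $\overline w^{\,k-1}=e^{-(k-1)(it+y)}$ becomes $O(e^{-k\eta/2})$. So $f_-$ also goes into the error.

For $f_+$ in the Bergman case, we may extend the $y$-integration to $+\infty$ with an error of the same kind. In both cases, for fixed $u>0$ the integration takes place over a compact subset of the unit disc, so it can be done term by term. With $\tau=(j+k)/2$, the $j$th term is
$$
c_j\,\frac{\tau^{-\kappa}u^{d-1}}{2\pi}\int_0^{2\pi}e^{i(j-k)t}a(u,t)e^{-2\tau\phi(u,t)}\,dt .
$$
Replacing $t$ by $t+i\eta$ bounds it by $C_k|c_j|e^{-j\eta/2}$, uniformly in $u$. We may therefore integrate the series in $u$.
\end{proof}

To each jump point we attach the entire function
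\begin{equation}\label{E:E}
E(\xi)=a(0,t_0)\int_0^\infty v^{d-1}e^{-p(v,\xi)}\,dv .
\end{equation}
It is positive on $\RR$, and we shall see that it is the scaling limit of $F$ at $t_0$.

\begin{lem}\label{L:zero}
If $\sigma(t_0)=\sigma$, then $E$ has a zero.
\end{lem}

\begin{proof}
Young's inequality gives $|E(\xi)|\le C\exp(C|\xi|^{1/\sigma})$. If $E$ had no zeroes, Hadamard's theorem would make $\log E$ a polynomial.

For real $\xi$, monotonicity gives $p(v,\xi)\asymp\sum|p_k||\xi|^{n_k}v^k$, as in Lemma \ref{L:size}. Let $\gamma$ be the largest of the ratios $n_k/k$ occurring in $p$. Then $\gamma>0$. The substitution $v=\xi^{-\gamma}v'$ shows that $E(\xi)\asymp\xi^{-d\gamma}$ for $\xi\ge1$. Thus $\log E(\xi)=-d\gamma\log\xi+O(1)$, which no polynomial satisfies.
\end{proof}

We can now state the precise result. Its proof, in \S\ref{S:reg}, rests on the estimates of \S\ref{S:est}. Pseudoconvexity is not needed.

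\begin{theo}\label{T:main}
Suppose that $\Omega$ has a jump point, and put $s_0=1/(1-\sigma)$.
\begin{enumerate}
\item[i)] For every $\omega\in D$ we have $K(\cdot,(0,\omega))\in G^{s_0}(\Ob)$.
\item[ii)] There is a set $\mathcal Z\subset D$, without limit points in $D$, with the following property. If $\zeta=(\zeta',\omega)\in\Omega$ and $\omega\notin\mathcal Z$, then $K(\cdot,\zeta)\notin G^s(\Ob)$ for $1\le s<s_0$.
\end{enumerate}
\end{theo}

For the domain \eqref{E:example} one finds $a_1(t)=\sin^2(t/2)$ and $a_2(0)=\frac12$. The only jump point is $t_0=0$, with $m=2$ and $n_1=2$. Thus
\begin{equation}\label{E:exvalues}
\sigma=\tfrac14,\qquad s_0=\tfrac43,\qquad p(v,\xi)=v^2+\tfrac12\xi^2v .
\end{equation}

\section{Estimates for Laplace transforms and shifted integrals}\label{S:est}

In this section $\Omega$ has a jump point, so that $\sigma$ is defined. The curve $\Gamma$ is any component of $\partial D$. We call a compact set $I\subset\RR$ \emph{zero-free} if none of the functions $E$ attached to $\Gamma$ has a zero with imaginary part in $I$. All but countably many points of $\RR$ are zero-free.

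\begin{prop}\label{P:est}
Fix $M>0$. The following hold for large $\tau$, real $t$ and complex $|\xi|\le M$.
\begin{enumerate}
\item[i)] We have $c\tau^{-d-1}\le F(t,\tau)\le C$. For complex $\tau'$ with $|\tau'-\tau|\le\tau/2$,
$$|F(t+\tau^{-\sigma}\xi,\tau')|\le CF(t,\tau).$$
\item[ii)] At each jump point,
$$\tau^{\kappa+d/m}F(t_0+\tau^{-\sigma}\xi,\tau)=E(\xi)+O(\tau^{-\epsilon}).$$
\item[iii)] If $I\subset[-M,M]$ is zero-free, then for $h\in I$,
$$|F(t+ih\tau^{-\sigma},\tau)|\ge c_IF(t,\tau).$$
\end{enumerate}
\end{prop}

\begin{proof}
Define $\ell$ by $\tau\phi^\sharp(\ell,t)=1$. Then $c/\tau\le\ell\le u_0$ for large $\tau$. We have $\tau\phi^\sharp\le1$ for $u\le\ell$, and $\tau\phi^\sharp\ge u/\ell$ for $u\ge\ell$. By Lemma \ref{L:size}, for each fixed $b>0$,
\begin{equation}\label{E:doubling}
\int_0^{u_0}u^{d-1}e^{-b\tau\phi(u,t)}\,du\asymp\ell^d .
\end{equation}
This proves the first assertion. For the others we take a large constant $R$ and distinguish two cases.

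Suppose first that $t$ is at distance at least $R\tau^{-\sigma}$ from the jump points. Given $\eta>0$, we claim that for large $R$ and $\tau$,
\begin{equation}\label{E:relative}
|\phi(u,t+\tau^{-\sigma}\xi)-\phi(u,t)|\le\eta\,\phi(u,t).
\end{equation}
In a small fixed neighborhood of a jump point, each $a_k\not\equiv0$ with $k\le m^*$ is a unit times $(t-t_0)^{n_k}$. Its relative change is therefore $O(M/R)$. The terms with $k>m^*$ change by $O(M\tau^{-\sigma}u^{m^*+1})$ in total. So the claim follows there from Lemma \ref{L:size}. Outside these neighborhoods $\phi\ge cu^{m_*}$, while the change is $O(M\tau^{-\sigma}u^{m_*})$. This proves \eqref{E:relative}.

For $\eta\le1/6$ we obtain $\Re\left(\tau'\phi(u,t+\tau^{-\sigma}\xi)\right)\ge\tau\phi(u,t)/4$, and
$$
\left|e^{-2\tau\phi(u,t+\tau^{-\sigma}\xi)}-e^{-2\tau\phi(u,t)}\right|\le C\eta\,e^{-\tau\phi(u,t)} .
$$
With \eqref{E:doubling}, the first inequality gives i). The amplitude $a$ changes by $O(\tau^{-\sigma})$, so for small $\eta$ the second gives $|F(t+\tau^{-\sigma}\xi,\tau)-F(t,\tau)|\le\frac12F(t,\tau)$. This gives iii). We now fix $R$.

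Suppose next that $|t-t_0|\le R\tau^{-\sigma}$ for a jump point $t_0$. Substitute $u=\tau^{-1/m}v$ in \eqref{E:F}. Let $\Phi$ be the left side of \eqref{E:scale}, now with $|\xi|\le R+M$. We may assume that $u_0$ is so small, independently of $R$ and $M$, that the terms of $\phi$ with $k>m$ total at most $a_m(t_0)u^m/10$ in modulus. Then $\Re(\tau'\Phi/\tau)\ge cv^m-C$. This gives
$$|F(t_0+\tau^{-\sigma}\xi,\tau')|\le C\tau^{-\kappa-d/m},$$
and together with \eqref{E:scale} it gives ii) for $|\xi|\le R+M$. Since $E>0$ on $[-R,R]$, we have $F(t,\tau)\asymp\tau^{-\kappa-d/m}$. Assertion i) follows. So does iii), because $E$ has no zero on the compact set $[-R,R]+iI$.
\end{proof}

Fix $h>0$. From now on constants may depend on $h$. For a large integer $\lambda$ we use the notation
$$
\psi(j)=\frac{h\,j^{1-\sigma}}{1-\sigma},\qquad \Lambda=\lambda^{(1+\sigma)/2},\qquad\delta=\lambda^{\sigma-1}.
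$$
Taylor's formula gives
\begin{equation}\label{E:linear}
\psi(\lambda+k)-\psi(\lambda)=hk\lambda^{-\sigma}+O(1)\qquad(|k|\le2\Lambda).
\end{equation}

By Proposition \ref{P:est} i) and a shift of contour, for every $M$ and all large $\tau$,
\begin{equation}\label{E:Fhat}
|\widehat F(l,\tau')|\le C_Me^{-M|l|\tau^{-\sigma}}\qquad(|\tau'-\tau|\le\tau/2).
\end{equation}
Since $|k^{1-\sigma}-j^{1-\sigma}|\le|k-j|\left(\frac{j+k}2\right)^{-\sigma}$, it follows that $|G_{kj}|\le Ce^{-2|\psi(k)-\psi(j)|}$ for all $j,k\ge1$. When $|k-\lambda|\le\Lambda$ and $|j-\lambda|\ge2\Lambda$ we have $|\psi(k)-\psi(j)|\ge c(j+\lambda)^{(1-\sigma)/2}$. For such $j,k$, therefore,
\begin{equation}\label{E:far}
|G_{kj}|=|G_{jk}|\le C(j+\lambda)^{-d-7}e^{-|\psi(k)-\psi(j)|}.
\end{equation}

Near the frequency $\lambda$ we replace $G$ by a differential operator. Fix an integer $J$ with $J(1-\sigma)/2\ge2d+10$. For $k,l\in\ZZ$ put
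$$
G^\lambda_{kl}=\sum_{q<J}\frac1{q!}\left(\frac{k+l}2\right)^q\partial_\tau^q\widehat F(k-l,\lambda).
$$
Cauchy's estimates in $\tau$, together with \eqref{E:Fhat}, give
\begin{equation}\label{E:T1}
|G^\lambda_{kl}|\le C(1+|k|+|l|)^Je^{-(h+1)|k-l|\lambda^{-\sigma}},
\end{equation}
and, for $|k|,|l|\le2\Lambda$,
\begin{equation}\label{E:T2}
|G_{\lambda+k,\lambda+l}-G^\lambda_{kl}|\le C\lambda^{-2d-10}e^{-(h+1)|k-l|\lambda^{-\sigma}}.
\end{equation}

On periodic functions $v=\sum v_le^{ilt}$, the matrix $G^\lambda$ represents the operator
$$
\mathcal G_\lambda v=\sum_{q+q'<J}\frac{1}{2^{q+q'}q!\,q'!}\,
D_t^{q}\left(\partial_\tau^{q+q'}F(t,\lambda)\,D_t^{q'}v\right),\qquad D_t=-i\partial_t .
$$
By Proposition \ref{P:est} i), a $\tau$-derivative of $F$ gains a factor $\lambda^{-1}$ and a $t$-derivative costs a factor $\lambda^\sigma$. Hence on $|\Im t|\le(h+1)\lambda^{-\sigma}$,
\begin{equation}\label{E:diffop}
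\mathcal G_\lambda=F(t,\lambda)+\delta\sum_{q<J}e_q(t)(\lambda^{-\sigma}\partial_t)^q,\qquad|e_q(t)|\le CF(\Re t,\lambda),
\end{equation}
with $e_q$ holomorphic and periodic.

The next lemma constructs an approximate column of an inverse of $G$. Its leading term is the shifted integral
$$
x_{\lambda+l}\approx\frac1{2\pi}\int_{[0,2\pi]+ih\lambda^{-\sigma}}\frac{e^{-ilt}}{F(t,\lambda)}\,dt .
$$

\begin{lem}\label{L:column}
Suppose that $\{h\}$ is zero-free. For large $\lambda$ there is a sequence $x$, supported in $|j-\lambda|\le\Lambda$, such that for all $j\ge1$
\begin{align*}
|x_j|&\le C\lambda^{d+1}e^{\psi(j)-\psi(\lambda)},\\
|(Gx)_j-\delta_{j\lambda}|&\le C(j+\lambda)^{-d-7}e^{\psi(j)-\psi(\lambda)}.
\end{align*}
If $[-h,h]$ is zero-free, the exponentials may be replaced by $e^{-|\psi(j)-\psi(\lambda)|}$.
\end{lem}

\begin{proof}
By Proposition \ref{P:est} i), iii) and Cauchy's estimates, there is $\eta\in(0,\frac12)$ such that $|F(t,\lambda)|\ge cF(\Re t,\lambda)$ on the strip $|\lambda^\sigma\Im t-h|\le2\eta$. On this strip \eqref{E:diffop} reads $\mathcal G_\lambda=F(1+\delta\mathcal R)$, where $\mathcal R$ is a polynomial in $\lambda^{-\sigma}\partial_t$ with bounded holomorphic coefficients. Set
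$$
v=\sum_{q<J}(-\delta\mathcal R)^q\frac1{F(t,\lambda)} .
$$
On the strip of half the width, Cauchy's estimates give $v=O(\lambda^{d+1})$ and $\mathcal G_\lambda v=1+O(\delta^J\lambda^{d+1})$. Computing Fourier coefficients on horizontal lines in that strip, we get
\begin{equation}\label{E:vl}
|v_l|\le C\lambda^{d+1}e^{(hl-\eta|l|)\lambda^{-\sigma}},\qquad
|(\mathcal G_\lambda v)_k-\delta_{k0}|\le C\lambda^{-d-7}e^{hk\lambda^{-\sigma}} .
\end{equation}

Let $x_{\lambda+l}=v_l$ for $|l|\le\Lambda$, and $x_j=0$ otherwise. The bound on $x$ follows from \eqref{E:linear}. For $|k|\le2\Lambda$,
$$
(Gx)_{\lambda+k}-(\mathcal G_\lambda v)_k
=\sum_{|l|\le\Lambda}\left(G_{\lambda+k,\lambda+l}-G^\lambda_{kl}\right)v_l-\sum_{|l|>\Lambda}G^\lambda_{kl}v_l .
$$
The first sum is $O(\lambda^{-d-7}e^{hk\lambda^{-\sigma}})$ by \eqref{E:T2}. So is the second, by \eqref{E:T1} and the factor $e^{-\eta|l|\lambda^{-\sigma}}$ in \eqref{E:vl}, because $\Lambda\lambda^{-\sigma}$ is a positive power of $\lambda$. This proves the bound on $Gx$ for $|j-\lambda|\le2\Lambda$. For the other $j$ it follows from \eqref{E:far} and the bound on $x$, once we note that the exponent $d+7$ in \eqref{E:far} may be replaced by any larger number.

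If $[-h,h]$ is zero-free, the same $v$ is holomorphic, with the same bounds, on $|\lambda^\sigma\Im t|\le h+\eta$. The argument then applies to the same $x$ with $-h,-\psi$ in place of $h,\psi$.
\end{proof}

For $f\in\mathcal H$ set
$$
S(f)=\sup_{j\ge1}\ j^{-d-2}e^{\psi(j)}|c_j(f)| .
$$

\begin{prop}\label{P:apriori}
Suppose that $\{h\}$ is zero-free. Then every $f\in\mathcal H$ with $S(f)<\infty$ satisfies
\begin{equation}\label{E:apriori}
S(f)\le C\Big(\|f\|+\sup_{k\ge1}e^{\psi(k)}|b_k(f)|\Big).
\end{equation}
If $[-h,h]$ is zero-free, then \eqref{E:apriori} holds for all $f\in\mathcal H$.
\end{prop}

\begin{proof}
Let $B$ be the expression in parentheses, and write $c_j=c_j(f)$. Since $G$ is Hermitian and $x$ has finite support,
$$
c_\lambda=\sum_k(Gc)_k\,\overline{x_k}-\sum_jc_j\,\overline{\left((Gx)_j-\delta_{j\lambda}\right)} .
$$
Lemma \ref{L:moments} gives $e^{\psi(k)}|(Gc)_k|\le CB$. So Lemma \ref{L:column} yields
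$$
\lambda^{-d-2}e^{\psi(\lambda)}|c_\lambda|\le CB+C\lambda^{-1}S(f)
$$
for large $\lambda$. The finitely many remaining coefficients are controlled by \eqref{E:poly}. Thus $S(f)\le CB+\frac12S(f)$, and \eqref{E:apriori} follows.

For the last statement, repeat the argument with the weight $\psi_R=\min\{\psi,R\}$. The corresponding supremum is finite by \eqref{E:poly}. The constants do not depend on $R$, because $-|\psi(j)-\psi(\lambda)|\le\psi_R(j)-\psi_R(\lambda)$. Let $R\to\infty$.
\end{proof}

\section{Regularity of the kernel and of the $\dbar$-Neumann problem}\label{S:reg}

\medskip
\centerline{\bf Positive regularity results}
\medskip

\begin{proof}[Proof of Theorem \ref{T:main}, part i)]
Fix a component $\Gamma$. We first check that $[-h,h]$ is zero-free for small $h$. Apply the first case in the proof of Proposition \ref{P:est} with $M=1$, and let $\tau\to\infty$ using part ii) of that proposition. This gives $|E(\xi)|\ge\frac12E(\Re\xi)$ when $|\Im\xi|\le1$ and $|\Re\xi|\ge R$. So each $E$ has finitely many zeroes in the strip $|\Im\xi|\le1$, and none is real.

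Now $b_k(K_\omega)=\overline\omega^{\,k-1}/2\pi$ decays exponentially. Proposition \ref{P:apriori} gives $|c_j(K_\omega)|\le C\exp(-cj^{1/s_0})$ for $j\ge1$. Hence $K_\omega$ is of class $G^{s_0}$ up to $\Gamma$. The assertion follows from \eqref{E:axis}.
\end{proof}

In the next two propositions we use the standard $L^2$ theory of the $\dbar$-Neumann problem [St]. We write $\vartheta$ for the formal adjoint of $\dbar$. We also use the theorem of Morrey and Nirenberg [MN]: solutions of the Dirichlet problem for $\Delta$ or $\Delta^2$ are analytic up to the boundary wherever the boundary and the data are analytic. In particular, analytic functions on $\partial\Omega$ extend to elements of $C^\omega(\Ob)$.

The first proposition is in the spirit of [DT] and [Km]. We include a proof of the version that we need.

\begin{prop}\label{P:flow}
Let $\Omega\subset\CC^2$ be bounded and pseudoconvex with real-analytic boundary. Suppose that $\partial\Omega$ carries a field $T$ as in Proposition \ref{P:field}. Then $P$ preserves $C^\omega(\Ob)$.
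\end{prop}

\begin{proof}
Let $z_1,z_2$ be the coordinates and $r\in C^\omega(\Ob)$ a defining function. Write $\partial_j=\partial/\partial z_j$, $r_j=\partial_jr$ and $L=r_2\partial_1-r_1\partial_2$. Regard $(0,1)$-forms $U$ as $\CC^2$-valued functions, and put
$$\nu(U)=r_1U_1+r_2U_2,\qquad BU=(\dbar U,\vartheta U).$$
Let $\mathcal D$ be the completion, in the norm $\|BU\|$, of the smooth forms with $\nu(U)=0$ on $\partial\Omega$.

\emph{Step 1: operators bounded on $\mathcal D$.} By the Morrey--Kohn--H\"ormander inequality, $\|BU\|$ controls the $L^2$ norms of $U$ and of its antiholomorphic derivatives. It then controls all first derivatives of $rU$ and of $\nu(U)$, since these vanish on the boundary. It also controls $LU$, because
$$
LU_1=-r_2\vartheta U-\partial_2\nu(U)+O(|U|),\qquad LU_2=r_1\vartheta U+\partial_1\nu(U)+O(|U|).
$$
Near the boundary, $L$ and the antiholomorphic derivatives span the kernel of $\partial r$. It follows that a first order operator is bounded from $\mathcal D$ to $L^2$ if it has the property:
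\begin{itemize}
\item[($*$)] at each point of $\partial\Omega$, its principal symbol at the complex covector $\partial r$ annihilates $\ker\nu$.
\end{itemize}
Indeed, the coefficient of the one remaining derivative is then the sum of a multiple of $\nu$ and a multiple of $r$. The bound depends only on the $C^1$ norms of the coefficients. The operator $B$ itself satisfies ($*$).

\emph{Step 2: the flow.} Extend $T=2\Re\sum T^j\partial_j$ analytically to $\Ob$. Along $\partial\Omega$ the form $\mathcal L_T\partial r$ annihilates $L$ and $\overline L$, since $[T,H]\subset H$. Its value on $W=\sum r_k\,\partial/\partial\overline z_k$ is $\sum r_jWT^j$. Replacing $T^j$ by $T^j+rg\overline{r_j}$ changes this value by $g(|r_1|^2+|r_2|^2)^2$. We choose $g\in C^\omega(\Ob)$ to make it zero on $\partial\Omega$. Then $\mathcal L_T\partial r$ is a multiple of $\partial r$ along $\partial\Omega$. The flow $\Phi_s$ of $T$ preserves $\Ob$, and $\Phi_s^*\partial r$ is a multiple of $\partial r$ along $\partial\Omega$.

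Let $\Pi$ be an analytic matrix on $\Ob$ that equals the orthogonal projection onto $\ker\nu$ on the boundary. Put
$$
A_s=I+(2\Pi-I)(\Pi\circ\Phi_s-\Pi).
$$
For small $s$ this matrix is invertible. At $x\in\partial\Omega$ it maps $\ker\nu$ at $\Phi_s(x)$ onto $\ker\nu$ at $x$. Thus $U\mapsto U_s:=A_s\,(U\circ\Phi_s)$ is a bijection of the smooth forms satisfying the boundary condition.

Define the differential operator $B_s$ by $B_sU_s=(BU)\circ\Phi_s$. It satisfies ($*$) for small real $s$. Its coefficients extend holomorphically to small complex $s$, and ($*$) persists by analytic continuation. So $B_s$ is a holomorphic family of bounded operators from $\mathcal D$ to $L^2$.

\emph{Step 3: analyticity along $T$.} Let $f\in C^\omega(\Ob)$ and $U=N\dbar f$, which is smooth on $\Ob$. Let $J_s$ be the Jacobian of $\Phi_s$. For small real $s$, a change of variables gives
$$
\int_\Omega\langle B_sU_s,B_{\overline s}V\rangle J_s=\int_\Omega\langle(\dbar f)\circ\Phi_s,A_{\overline s}^{-1}V\rangle J_s\qquad(V\in\mathcal D).
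$$
The sesquilinear form on the left and the functional on the right are holomorphic in $s$. At $s=0$ the form is the inner product of $\mathcal D$. Hence $U_s$ is an analytic function of $s$ with values in $\mathcal D$.

By Kohn's formula $Pf=f-\vartheta U$, the function $(Pf)\circ\Phi_s$ is analytic in $s$ with values in $L^2(\Omega)$. That is, $\|T^qPf\|\le C^{q+1}q!$ for all $q$.

\emph{Step 4: the boundary values.} Take local analytic coordinates in which $T=\partial_t$ and $\Omega=\{y>0\}$. The Cauchy--Riemann equations express $\partial_yPf$ through tangential first derivatives of $Pf$, with analytic coefficients. So $\partial_y\partial_t^qPf$ is locally bounded by $C^{q+1}q!$ in $L^2(dy;H^{-1})$. The trace of $\partial_t^qPf$ on $y=0$ then satisfies such a bound locally in $H^{-1}$.

It follows that the analytic wave front set of $Pf|_{\partial\Omega}$ consists of covectors annihilating $T$. Since $\overline LPf=0$, these covectors also annihilate $H$ (see [H\"o, \S\S8.5--8.6]). The wave front set is therefore empty. Thus $Pf$ is harmonic with analytic boundary values, and $Pf\in C^\omega(\Ob)$.
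\end{proof}

\begin{prop}\label{P:relations}
Let $\Omega\subset\CC^n$ be bounded and pseudoconvex with real-analytic boundary. If $N$ preserves analyticity on $\Ob$, then so does $P$. If $P$ does, then condition Q holds, and when $n=2$ the operator $N$ preserves analyticity as well.
\end{prop}

\begin{proof}
The first statement follows from $P=I-\vartheta N\dbar$. Assume now that $P$ preserves $C^\omega(\Ob)$.

Given $\chi\in C_0^\infty(\Omega)$, solve $\Delta^2v=\Delta\chi$ with $v\in H^2_0(\Omega)$. The function $\chi-\Delta v$ is harmonic in $\Omega$ and analytic up to the boundary. Also $\Delta v$ is orthogonal to the Bergman space. So $P\chi=P(\chi-\Delta v)\in C^\omega(\Ob)$, which is condition Q.

Let $n=2$, let $\alpha$ be analytic on $\Ob$, and let $U=N\alpha$. The coefficient $g$ of $\dbar U$ vanishes on $\partial\Omega$, and $\Delta g$ is a constant multiple of the coefficient of $\dbar\alpha$. Hence $g\in C^\omega(\Ob)$.

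The function $f=\vartheta U$ is orthogonal to the Bergman space, and $\dbar f=\alpha-\vartheta\dbar U$ is analytic on $\Ob$. Since $\Ob$ has a Stein neighborhood basis [DF2], there is $v\in C^\omega(\Ob)$ with $\dbar v=\dbar f$. So $f=v-Pv\in C^\omega(\Ob)$.

It remains to show that $U$ is analytic at a given $x\in\partial\Omega$. Near $x$, use the Cauchy--Kovalevskaya theorem to solve $\vartheta\dbar b=f$ with $b$ and $\nabla b$ vanishing on $\partial\Omega$. Let $U'$ equal $U-\dbar b$ in $\Omega$ and $0$ outside. Since $\nu(U')=0$ on the boundary, $\partial_1U'_1+\partial_2U'_2=0$ in a full neighborhood of $x$. Thus the bounded form $\overline{U'_2}\,d\overline z_1-\overline{U'_1}\,d\overline z_2$ is $\dbar$-closed. It equals $\dbar\Theta$ near $x$ for a continuous function $\Theta$, which is holomorphic outside $\Ob$.

Tr\'epreau's theorem [Tr] states that if a hypersurface contains no germ of complex hypersurface at $x$, then holomorphic functions on one of its two sides extend across $x$. That side cannot be the pseudoconvex one. After subtracting a holomorphic function we may therefore assume that $\Theta=0$ outside $\Omega$. In $\Omega$ we have $\Delta\Theta=4\overline g$. Hence $\Theta$ is analytic up to the boundary at $x$, and so is $U$.
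\end{proof}

\medskip
\centerline{\bf Negative regularity results}
\medskip

Proposition \ref{P:apriori} holds on lines lying beyond the zeroes of $E$, but only for functions already known to be regular. We show that if many of the $K_\omega$ were regular, then $1/E$ could have no pole.

\begin{proof}[Proof of Theorem \ref{T:main}, part ii)]
Choose a jump point with $\sigma(t_0)=\sigma$, and let $\Gamma$ be the curve containing it. By Lemma \ref{L:zero}, the corresponding function $E$ has a zero $\xi_0$. Fix a zero-free $h>|\xi_0|+2$, and put
$$
\mathcal Z=\{\omega\in D;\ S(K_\omega)<\infty\}.
$$
If $K(\cdot,(\zeta',\omega))\in G^s(\Ob)$ with $s<s_0$, then \eqref{E:axis} gives $|c_j(K_\omega)|\le C\exp(-cj^{1/s})$. Since $1/s>1-\sigma$, this implies $\omega\in\mathcal Z$. We assume that $\mathcal Z$ has a limit point in $D$ and derive a contradiction.

\emph{Step 1: extending the estimate.} For $\lambda\ge1$ define $f_\lambda\in\mathcal H$ by $\langle g,f_\lambda\rangle=2\pi c_\lambda(g)$ for all $g\in\mathcal H$. Then
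\begin{equation}\label{E:flambda}
b_k(f_\lambda)=\delta_{k\lambda},\qquad\|f_\lambda\|\le C\lambda^{d+1},\qquad c_j(f_\lambda)=\overline{c_\lambda(f_j)} .
\end{equation}
Let $\mathcal X$ be the Hilbert space of those $f\in\mathcal H$ for which
$$
\|f\|_{\mathcal X}^2=\|f\|^2+\sum_{k\ge1}e^{2\psi(k)}|b_k(f)|^2<\infty .
$$
It contains every $K_\omega$ and every $f_\lambda$. For $g\in\mathcal X$,
$$
\langle g,K_\omega\rangle_{\mathcal X}=g(\omega)+\frac1{2\pi}\sum_{k\ge1}e^{2\psi(k)}b_k(g)\,\omega^{k-1}.
$$
This is a holomorphic function of $\omega\in D$. The coefficient of $\omega^{\lambda-1}$ in its Laurent series near $\Gamma$ is $\langle g,f_\lambda\rangle_{\mathcal X}/2\pi$. If it vanishes on $\mathcal Z$, it vanishes identically, and then $g\perp f_\lambda$ in $\mathcal X$.

Hence each $f_\lambda$ lies in the closure in $\mathcal X$ of the span of $\{K_\omega;\ \omega\in\mathcal Z\}$. On that span, Proposition \ref{P:apriori} gives $S(f)\le C\|f\|_{\mathcal X}$. The functionals $c_j$ are continuous, so $S(f_\lambda)\le C\|f_\lambda\|_{\mathcal X}\le Ce^{\psi(\lambda)}$. Using the symmetry in \eqref{E:flambda} when $j<\lambda$, we obtain
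\begin{equation}\label{E:decay}
|c_j(f_\lambda)|\le C(j+\lambda)^{d+2}e^{-|\psi(j)-\psi(\lambda)|}\qquad(j,\lambda\ge1).
\end{equation}

\emph{Step 2: an equation in a wide strip.} For large $\lambda$ set
$$
v(t)=\sum_{|l|\le2\Lambda}c_{\lambda+l}(f_\lambda)e^{ilt}.
$$
By \eqref{E:decay} and \eqref{E:linear}, $|v_l|\le C\lambda^{d+2}e^{-h|l|\lambda^{-\sigma}}$. For $|k|\le\Lambda$, Lemma \ref{L:moments} and \eqref{E:flambda} give
$$
\sum_{j\ge1}G_{\lambda+k,j}\,c_j(f_\lambda)=\delta_{k0}+O(e^{-c\lambda}).
$$
We estimate the terms with $|j-\lambda|>2\Lambda$ by \eqref{E:far} and \eqref{E:decay}. In the others we replace $G$ by $G^\lambda$, using \eqref{E:T2}. The result is
$$
|(\mathcal G_\lambda v)_k-\delta_{k0}|\le C\lambda^{-4}e^{-h|k|\lambda^{-\sigma}}\qquad(|k|\le\Lambda).
$$
For $|k|>\Lambda$, \eqref{E:T1} gives $|(\mathcal G_\lambda v)_k|\le C\lambda^{d+3}|k|^Je^{-h|k|\lambda^{-\sigma}}$. Summing the Fourier series, we find that
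\begin{equation}\label{E:wide}
v=O(\lambda^{d+3}),\qquad\mathcal G_\lambda v=1+O(\lambda^{-1})\qquad\text{on }|\Im t|\le(h-1)\lambda^{-\sigma}.
\end{equation}

\emph{Step 3: the zero of $E$.} Put $V_\lambda(\xi)=\lambda^{-\kappa-d/m}v(t_0+\lambda^{-\sigma}\xi)$. The disc $|\xi-\xi_0|\le1$ corresponds to a subset of the strip in \eqref{E:wide}. We may assume that $\epsilon\le1-\sigma$. By \eqref{E:diffop} and Proposition \ref{P:est} ii), on this disc
\begin{equation}\label{E:final}
|EV_\lambda-1|\le C\lambda^{-\epsilon}\Big(1+\sum_{q<J}|V_\lambda^{(q)}|\Big),\qquad|V_\lambda|\le C\lambda^{d+3}.
\end{equation}

Let $A'\Subset A$ be annuli centered at $\xi_0$, contained in the disc, on which $E$ does not vanish. By \eqref{E:final} and Cauchy's estimates,
$$
\sup_{A'}|V_\lambda|\le C\Big(1+\lambda^{-\epsilon}\sup_A|V_\lambda|\Big).
$$
Apply this along a fixed chain of nested annuli, at least $(d+3)/\epsilon$ times. It shows that $V_\lambda$ is bounded, uniformly in $\lambda$, on a circle about $\xi_0$. As $V_\lambda$ is entire, the numbers $V_\lambda^{(q)}(\xi_0)$ with $q<J$ are then bounded as well. At $\xi=\xi_0$, \eqref{E:final} becomes $1\le C\lambda^{-\epsilon}$, which is false for large $\lambda$.
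\end{proof}

\begin{proof}[Proof of Theorem \ref{T:maingen}]
Propositions \ref{P:field} and \ref{P:flow} show that iv) implies ii). By Proposition \ref{P:relations}, ii) is equivalent to iii) and implies condition Q, hence i). By Theorem \ref{T:main} ii), condition i) implies iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
Let $q$ be the polynomial in \eqref{E:example}, and let $|w|\le1$. With $x=\Re\langle z,X\rangle$, the second derivative of $q$ in the direction $(X,Y)$ is at least
$$
2|Y|^2-8|x||Y|+12x^2\ge0 .
$$
So $q$ is convex on $\{|w|\le1\}$, and the domain is convex. Since $q(0)=0$, the radial derivative of $q$ is positive where $q=1$. The boundary is therefore a real-analytic hypersurface.

The function $q$ is the squared norm of the holomorphic map with components $w$, $(w-1)z_j/\sqrt2$ and $z_jz_k$. This map is an immersion except at $(0,1)$, which gives strict pseudoconvexity elsewhere. The remaining assertions follow from Theorem \ref{T:main}, \eqref{E:exvalues} and Proposition \ref{P:relations}.
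\end{proof}

\end{document}
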